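\documentclass[runningheads]{llncs}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathit{OPT}}
\newcommand{\LB}{\mathit{LB}}
\newcommand{\ind}[1]{\mathbf{1}[#1]}
\newcommand{\para}[1]{\smallskip\noindent\textbf{#1}}

\begin{document}
\title{Computing Near-Optimal Adaptive Policies for the Expected Makespan}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Scheduling jobs with random durations on $m$ identical machines, so as to
minimize the expected makespan, is a basic problem of stochastic scheduling.
For general distributions, the best known guarantee against an optimal adaptive
policy is the factor $2-1/m$ of Graham's list scheduling, even for two machines.

We give a polynomial-time approximation scheme for every fixed $m$ and
arbitrary distributions. The scheme stays polynomial when $m$ is part of the
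input, provided that the longest and the shortest possible duration of each job
are within a constant factor. It needs no extra machines.

The proof has two parts. In the first, we replay an optimal policy in order of
starting times and show that a constant number of rounds of decisions suffices.
In the second, we approximate every problem with constantly many rounds whose
cost is monotone in the numbers of running jobs. These numbers cannot be
rounded by a fixed relative amount, but they can be rounded to a small fraction
of their standard deviation. This yields a finite abstraction whose size is
independent of the numbers of jobs and machines.
\end{abstract}

\section{Introduction}

Makespan minimization on $m$ identical machines is one of the oldest problems
of scheduling theory. Graham showed that list scheduling, which starts an
arbitrary job whenever a machine is free, is within a factor $2-1/m$ of the
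optimum~\cite{Graham}. Approximation schemes were later found for fixed
$m$~\cite{Sahni} and for arbitrary $m$~\cite{HS}.

In the stochastic version, $P\,\|\,\E[C_{\max}]$, the durations are independent
random variables with known distributions, and a duration is learnt only by
running the job. A solution is a policy, which may adapt its decisions to what
it has observed~\cite{MRW}. Optimal policies are known for special
distributions, for instance exponential ones~\cite{BDF} and, on two machines,
certain two-point ones~\cite{BBCP}. For general distributions Graham's analysis
applies to every realization (see e.g.~\cite{SS}), and we know of no better
guarantee for any $m\ge2$. So it has been open whether the deterministic
approximation schemes have a stochastic counterpart, even for two machines.

Two neighbouring lines of work do not answer this question. The first compares
with the best \emph{fixed assignment} of jobs to machines. It has produced
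constant factors~\cite{KRT,GKNS}, and approximation schemes for special
distributions~\cite{GI,DKLN}; see~\cite{AGIOS} for a recent account. However,
the best fixed assignment can be worse than the best policy by a factor
$\Omega(\log m/\log\log m)$~\cite{GKNS}. The second line compares with the best
policy, but for the sum of the completion times. Its recent approximation
schemes concern jobs that take either a known time or no time at
all~\cite{AHSU,Hwang}.

In this paper we answer the question for every fixed $m$: there is a
polynomial-time approximation scheme for arbitrary distributions. We obtain it
from a more general theorem, in which $m$ is part of the input. Loosely
speaking, the theorem only requires that the jobs which can be both very short
and much longer carry the load of a bounded number of machines. We do not
settle the case in which this load is unbounded.

Our first step resembles the method of Meyer, Esparza and Offtermatt for the
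expected execution time of a probabilistic workflow net~\cite{MEO}. That time
is also a maximum over parallel activities. They process the activities
earliest-first and measure all times from the current starting time, which
turns the execution into a finite Markov chain. We study a problem
in which the decisions matter. We replay an optimal policy earliest-first, and
record for each running job only how many ticks of a clock it has survived. As
in~\cite{MEO}, the resulting state space is finite but exponential. Most of the
paper shows how to compress it.

The usual way to compress is to round the probabilities. For large $m$ this is
not available: whether all machines are occupied at some moment depends on
fluctuations of order $\sqrt m$, or even of order $1$. Instead we round each
number of running jobs upwards, to a small fraction of its own standard
deviation. We pay for this by making the jobs slightly longer, in a way that no
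policy can detect. We then describe the running jobs by a sample of their
rounded futures. It follows that a decision tree of constant size is nearly
optimal, and we find one by dynamic programming.

Several ingredients come from earlier work. Block policies, and dynamic
programming over signatures, are due to Bhalgat, Goel and Khanna~\cite{BGK} and
were developed in~\cite{LY,FLX}. There the state is observed and changes a
bounded number of times, whereas here the running jobs hide their durations and
$\Theta(m)$ of them can end at once. Our samples are sparse sampling
trees~\cite{KMN}, and we analyze them with the nested distance of Pflug and
Pichler~\cite{PP12,PP26}. Signatures made of exponential sums appear
in~\cite{LD,DKS}. Separating the scales of the jobs (see e.g.~\cite{SW}),
treating rare huge outcomes apart~\cite{GMZ,Hwang}, and stretching a policy
onto a grid~\cite{AHSU,Hwang} are also known devices.

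Proofs omitted from the main text are given in the Appendix.

\section{Preliminaries}\label{sec:prelim}

\para{Instances and policies.} An \emph{instance} has $m$ identical machines
and $n\ge m$ jobs. The \emph{durations} $X_1,\dots,X_n\ge0$ are independent,
and each is given by a finite list of rational values and probabilities. A
machine runs one job at a time, without interruption. A \emph{policy} $\pi$
decides when and where to start the jobs, using only the completions observed
so far and coin flips. It may leave machines idle. A job of duration $0$
completes at once, and the policy may react at the same instant. The
\emph{makespan} $C_\pi$ is the last completion time, and
$\OPT=\inf_\pi\E C_\pi$.

\para{List scheduling.} Let $M=\max_jX_j$, $W=\frac1m\sum_jX_j$ and
$\LB=\max(\E M,\E W)$. If a policy switches to list scheduling at time $\tau$,
then its makespan is at most
\begin{equation}\label{eq:graham}
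\tau+M+\tfrac1m\Bigl(\sum\nolimits_jX_j-M\Bigr)\;\le\;\tau+M+W .
\end{equation}
Indeed, if job $l$ starts after $\tau$, then all machines run other jobs from
$\tau$ until its start, and so it ends by $\tau+W+(1-1/m)X_l$. It follows that
$\LB\le\OPT\le2\LB$. The value $\LB$ can be computed in polynomial time. The
case $\LB=0$ is trivial, and we scale the durations so that $\LB=1$.

\para{Regular instances.} We write $\min X_j$ and $\max X_j$ for the extreme
values that $X_j$ can take.

\begin{definition}[Regular instances]
Let $\rho\ge2$ be an integer. Job $j$ is \emph{tame} if
$\min X_j\ge\min(\max X_j,\LB)/\rho$, and \emph{wild} otherwise. An instance is
\emph{$\rho$-regular} if $\sum_{j\text{ wild}}\E X_j\le\rho\cdot\LB$.
\end{definition}

\begin{theorem}\label{thm:main}
For every $\rho$ and $\eps>0$ there is a polynomial-time algorithm that, given
a $\rho$-regular instance with any number of machines, computes a policy $\pi$
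with $\E C_\pi\le(1+\eps)\OPT$.
\end{theorem}

The algorithm is deterministic. The policy flips coins, and computes each
decision in expected polynomial time. Since $\sum_j\E X_j\le m\cdot\LB$, every
instance with $m\le\rho$ is $\rho$-regular. So we obtain:

\begin{corollary}
Minimizing the expected makespan over all policies has a polynomial-time
approximation scheme in each of the following cases:
\begin{itemize}
\item[(1)] $m$ is fixed, and the distributions are arbitrary;
\item[(2)] $m$ is part of the input and, for a fixed $\rho$, every job
satisfies $\max X_j\le\rho\min X_j$ or $\min X_j\ge\LB/\rho$.
\end{itemize}
\end{corollary}

\begin{example}\label{ex:one}
Let $m$ be large and even. There are $m$ jobs that last $1$ or $3$, with
probability $1/2$ each, and $m/2$ jobs that last $2$. All jobs are tame for
$\rho=3$. Start the random jobs at time $0$, and the others as machines become
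free. If $N$ jobs last $3$, then the makespan is $3$ for $N\le m/2$ and $5$
otherwise. So its expectation is close to $4$. Changing the probabilities by
only $m^{-1/3}$ moves it close to $3$ or to $5$.
\end{example}

\para{Truncation.} From now on $\eps$ is small, $1/\eps$ is an integer, and
$O(\cdot)$ hides absolute constants. We aim at expected makespan
$\OPT+O(\eps)$, which suffices after rescaling $\eps$. Since
$\sum_{i\ge0}2^i\Pr[M>2^i]\le2\,\E M\le2$, there is $H=2^i$ with
$i\le2/\eps^3$ and $H\Pr[M>H]\le\eps^3$. Let $D=H/\eps^2$. The \emph{truncated
instance} is obtained by conditioning every $X_j$ on $X_j\le H$. We denote its
optimum by $\OPT'$.

\begin{lemma}\label{lem:trunc}
We have $\OPT'\le2$. Let $0\le\zeta\le1$, and let $\pi$ be a policy for the
truncated instance with $\E\min(C_\pi,D)\le\OPT'+\zeta$. Then $\pi$ can be
turned into a policy for the original instance with expected makespan at most
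$\OPT+\zeta+O(\eps)$.
\end{lemma}

We work with the truncated instance from here on, and keep the original
division into tame and wild jobs. We have $X_j\le H$, $\sum_j\E X_j\le m$ and
$\sum_{j\text{ wild}}\E X_j\le\rho$. Tame jobs still satisfy
$\min X_j\ge\min(\max X_j,1)/\rho$.

\section{Tick Policies}\label{sec:tick}

We replace continuous time by a constant number of ticks, each with a constant
number of rounds of decisions.

\para{Separating the scales.} Given a threshold $b$ with $1/b$ an integer, let
\begin{gather*}
\delta=\eps b,\qquad K=H/\delta,\qquad T=D/\delta,\qquad\Lambda=\rho/b,\\
\gamma=\eps/(D\Lambda),\qquad B=3\Lambda/\gamma+2,\qquad
a=a(b)=\eps^2\delta/(\rho TB).
\end{gather*}
Here $\delta$ is the length of a tick, $T$ is the number of ticks, and $B$ is
the number of rounds per tick. Durations up to $a$ are tiny compared with a
tick, while durations above $b$ span many ticks. To measure what lies in
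between, let
\[
Z_j=\min(X_j,b)\cdot\ind{X_j>a}\quad\text{for wild $j$,}
\]
and call a tame job \emph{medium} if $\max X_j>a$ and $\min X_j\le b$.

\begin{lemma}\label{lem:gap}
Let $b_0=\eps/\rho$ and $b_{i+1}=a(b_i)$. For some $i<(3\rho+2)/\eps$ the
threshold $b=b_i$ satisfies $\sum_{j\text{ wild}}\E Z_j\le\eps$ and
$\sum_{j\text{ medium}}\E X_j\le\eps m$. No medium job lasts longer than
$\eps$.
\end{lemma}

We fix this $b$. All the parameters above, and their reciprocals, are then
bounded by functions of $\eps$ and $\rho$. We run the medium jobs first, by
list scheduling, and wait for their completion. By~\eqref{eq:graham} this takes
expected time at most $2\eps$. Removing them does not increase the optimum,
since a policy can simulate them. So we assume that there are no medium jobs.

\para{Tick schedules.} Job $j$ is \emph{long} if $X_j>b$. Its \emph{length} is
$L_j=\lceil X_j/\delta\rceil\le K$ if it is long, and $L_j=0$ otherwise. A tame
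job is now either always long, or always has duration at most $a$. Let
$Y_j=X_j\ind{X_j\le a}$, and call $s_j=\E Y_j$ the \emph{weight} of $j$. We
write $s(S)=\sum_{j\in S}s_j$.

A \emph{tick schedule} releases jobs in ticks $t_j\in\{1,\dots,T\}$. A long job
keeps a machine until the end of tick $t_j+L_j$. The number of machines free at
the beginning of tick $t$, the weight released in it, and the last busy tick are
\[
f_t=m-|\{j:t_j<t\le t_j+L_j\}|,\qquad w_t=\sum_{j:\,t_j=t}s_j,\qquad
\ell=\max_j(t_j+L_j).
\]
The schedule is \emph{feasible} if it releases all jobs, and releases at most
$f_t$ long jobs in each tick $t$. Its \emph{cost} is
\[
\Psi=\min\Bigl(D,\;\delta\ell+\sum_{t\le T}(w_t-\delta f_t)^+\Bigr)
\]
if it is feasible, and $\Psi=D$ otherwise. So weight that does not fit into the
free machines is paid for as overtime.

\para{Batch policies.} A \emph{batch policy} builds a tick schedule. Every tick
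consists of $B$ rounds, and in each round the policy releases a set of jobs,
possibly empty. After the round it learns which of these jobs are long. For
$u\ge1$, it learns whether $L_j>u$ at the beginning of tick $t_j+u+1$. Observe
that all it knows about a running job is its age in ticks.

\begin{theorem}\label{thm:tick}
\begin{itemize}
\item[(1)] Some batch policy satisfies $\E\Psi\le\OPT'+O(\eps)$.
\item[(2)] Every batch policy can be executed, with polynomial overhead, by a
policy $\pi$ with $\E\min(C_\pi,D)\le(1+\eps)\E\Psi+O(\eps)$.
\end{itemize}
\end{theorem}

For (1) we replay a policy earliest-first on a slightly slower clock. Within a
tick only the wild jobs reveal anything, and regularity lets us group them into
few blocks. For (2) the difficulty is that a real policy must wait for time $b$
to see that a wild job is long. Lemma~\ref{lem:gap} pays for this waiting.

\section{Computation of a near-optimal policy}\label{sec:comp}

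Finding a good batch policy is a special case of the following problem.

\begin{definition}[Release problems]
A \emph{release problem} with $R$ rounds and $K$ levels has $n$ jobs with
weights $s_j\in[0,1]$ and independent lengths $L_j\in\{0,\dots,K\}$, a script,
and a cost function.
\begin{itemize}
\item The \emph{script} is a sequence of steps. It contains the \emph{release
steps} $1,\dots,R$ in this order. For each $r$ it contains, after step $r$ and
in this order, the \emph{reveal steps} $(r,0),\dots,(r,K-1)$.
\item At release step $r$ the policy chooses a set $S_r$ of jobs not chosen
before. At reveal step $(r,u)$ it learns the set $\{j\in S_r:L_j>u\}$. The size
of this set is the \emph{count} $N_{r,u}$.
\item The \emph{cost} $\Phi\in[0,1]$ is a polynomial-time computable function
of the sizes $|S_r|$, the weights $s(S_r)$, and the array
$N\in\mathbb N^{R\times K}$. It is nondecreasing in every count and
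$1$-Lipschitz in every weight.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:release}
For fixed $R$, $K$ and $\zeta>0$, one can compute in polynomial time a policy
for a given release problem whose expected cost exceeds the optimum by at most
$\zeta$.
\end{theorem}

We first round the counts, then reduce the policies to trees of constant size,
and finally search for a good tree. Let $1/\eta$ be an integer with
$\eta\le\min(\zeta,1)/(8R^2K)$. In this section a \emph{constant} depends only
on $R$, $K$ and $\eta$.

\subsection{A finite abstraction of the counts}

A \emph{frame} consists of a centre $c_u\in\{0,\dots,n\}$ and a mesh
$g_u\in\{1,\dots,n\}$ for each level $u<K$. The \emph{symbol} of a count $N$ at
level $u$ is
\[
z=\Bigl\lfloor\frac{N-c_u+U}{g_u}\Bigr\rfloor,
\]
where $U$ is a fresh uniform element of $\{0,\dots,g_u-1\}$. If
$|z|>\Gamma:=\eta^{-4}$, we replace $z$ by $\infty$. So the symbols form an
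alphabet $\Sigma$ of constant size. A finite symbol is \emph{decoded} as
$\hat N=(c_u+g_u(z+1)-1)^+$, and we have
\begin{equation}\label{eq:decode}
N\le\hat N\le N+2(g_u-1).
\end{equation}
Suppose that every released set is given a frame. The \emph{abstract cost} is
$1$ if some count $N_{r,u}$ has the symbol $\infty$, and otherwise it is $\Phi$
evaluated at the decoded counts. By monotonicity it is never smaller than the
true cost, whatever the frames are.

Let $S$ be a set of jobs, and let $\mu_u$ and $\sigma_u^2$ be the mean and the
variance of $|\{j\in S:L_j>u\}|$. The \emph{canonical frame} of $S$ is
\[
c_u=\lfloor\mu_u\rfloor,\qquad
g_u=\begin{cases}\lceil\eta\sigma_u/4\rceil&\text{if }\sigma_u\ge\eta^{-3},\\
1&\text{otherwise.}\end{cases}
\]
Observe that $\sigma_u\le\eta^{-3}g_u$, and that counts of small variance are
not rounded at all. The \emph{abstract problem} asks to minimize the expected
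abstract cost when every released set gets its canonical frame.

\begin{lemma}\label{lem:slack}
The optimum of the abstract problem exceeds the optimum of the release problem
by at most $2RK\eta$.
\end{lemma}

\begin{example}
The count $N$ of Example~\ref{ex:one} has standard deviation $\sqrt m/2$, and
so its mesh is about $\eta\sqrt m/8$. Replacing $N$ by $\hat N$ changes the
probability of $N\le m/2$ by $O(\eta)$. The same change is caused by raising
the probability of duration $3$ by $O(\eta/\sqrt m)$, which changes the joint
distribution of all durations by only $O(\eta)$.
\end{example}

\subsection{Forecasts and plans}

The symbols determine the abstract cost, but they do not suffice for making
decisions.

\begin{example}
One job has length $1$ or $2$, and another has length $1$ or $5$. If exactly
one of them survives level $1$, then the count is $1$ in both cases. However, a
good policy may need to know whether the survivor has length $2$ or $5$.
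\end{example}

We supply the missing information by sampling. Let $\beta$ be a constant, fixed
in Lemma~\ref{lem:plan}. Consider a released set with a frame, whose next
reveal step is at level $u$, and let $I$ contain its jobs with $L_j\ge u$. A
\emph{forecast} is a complete $\beta$-ary tree of depth $K-u$ with edges
labeled by symbols. It is generated as follows. The root has level $u$ and
carries $I$. Consider a node at level $k<K$. Each of its children, independently,
inherits each job $j$ of the node independently with probability
$\Pr[L_j>k\mid L_j\ge k]$. The edge to the child is labeled by the symbol, at
level $k$, of the number of inherited jobs. Only the labels are kept.

Before every release step we draw a fresh forecast for each set released so
far. The \emph{history} at that step consists of the symbols of all counts
revealed so far, and of all forecasts drawn so far. The histories at the steps
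$1,\dots,R$ form a tree $\mathcal T$ with a constant number of nodes.

\begin{definition}[Plans]
A \emph{plan} assigns to each node $v$ of $\mathcal T$ a set $S_v$ of jobs and
a frame, so that the sets along every path are disjoint. It defines the policy
that, at history $v$, releases $S_v$ with this frame.
\end{definition}

\begin{lemma}\label{lem:plan}
For a suitable constant $\beta$, there is a plan with canonical frames whose
expected abstract cost exceeds the optimum of the abstract problem by at most
$2R^2K\eta$.
\end{lemma}

\subsection{Searching for a plan}

Fix a node $v$ and its frame, and suppose that the set $S$ is released at $v$.
The \emph{record} of $S$ lists all symbols that concern $S$: those of its $K$
counts, and the labels of all its forecasts. It has a constant number $Q$ of
entries. Entry $k$ is the symbol, at a fixed level $u_k$, of a sum
\[
N^{(k)}=\sum_{j\in S}J_{j,k},\qquad J_{j,k}\in\{0,1\}.
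\]
The vectors $J_j\in\{0,1\}^Q$ are independent, and the distribution of $J_j$ is
easily computed from that of $L_j$. Forecasts continue the true process with
its own transition probabilities, and so $N^{(k)}$ is distributed as the count
of $S$ at level $u_k$. For $\omega\in\mathbb R^Q$ let
\[
\chi_\omega(S)=\prod_{j\in S}
\E\exp\Bigl(\mathrm i\sum\nolimits_k\omega_kJ_{j,k}/g_{u_k}\Bigr).
\]

\begin{lemma}\label{lem:sig}
There are a set $\Omega\subseteq\mathbb R^Q$ of constant size and a constant
$\lambda\in(0,\eta]$, both independent of the jobs, with the following property.
Let $S$ and $S'$ be sets whose means $\mu_u$ and variances $\sigma_u^2$ differ
by at most $1$. Give both the canonical frame of $S$, and suppose that
$|\chi_\omega(S)-\chi_\omega(S')|\le\lambda$ for all $\omega\in\Omega$. Then
the total variation distance between their records is at most $3\eta$.
\end{lemma}

\begin{proof}[of Theorem~\ref{thm:release}]
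When a plan reaches $v$, the jobs of $S_v$ are independent of everything seen
so far. So the plan can be simulated by drawing an independent record for every
node, and following the path that the records determine. The distribution of
$(N^{(k)})_k$ on $\{0,\dots,n\}^Q$ can be computed by convolution. Hence the
expected abstract cost of a plan can be computed exactly in polynomial time.

We enumerate the polynomially many assignments of frames to nodes. For each of
them we process the jobs $1,\dots,n$ in turn. A job can be added to any set of
nodes that contains at most one node of every path, which gives constantly many
options. The \emph{signature} of a partial plan lists, for every node $v$, the
size $|S_v|$, the weight $s(S_v)$, the means and variances of the counts of
$S_v$, and the numbers $\chi_\omega(S_v)$ for $\omega\in\Omega$. All entries
have modulus at most $n$. So, using $O(\log n)$ bits of each entry, we can sort
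the partial plans into polynomially many classes, within which the sizes agree
and the other entries differ by at most $\lambda/n$. After each job we keep one
partial plan per class. At the end we output the kept plan with the least
expected abstract cost, over all assignments of frames.

Consider the plan of Lemma~\ref{lem:plan} and its frames. Adding a job either
adds a number to an entry, or multiplies the entry by a number of modulus at
most $1$. Neither operation increases a difference. By induction on the jobs,
some kept plan has the same sizes as this plan, and all other entries within
$\lambda$. By Lemma~\ref{lem:sig}, the two plans can be coupled so that they
follow the same path and see the same symbols with probability at least
$1-3R\eta$. In that case their abstract costs differ by at most $R\eta$.
Together with Lemmas~\ref{lem:slack} and~\ref{lem:plan}, the total loss is at
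most $2RK\eta+2R^2K\eta+4R\eta\le\zeta$. Finally, the true cost of the output
plan is at most its abstract cost. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:main}]
Batch policies are the policies of a release problem with $R=TB$ rounds. Let
$t(r)$ be the tick of round $r$. Step $(r,0)$ directly follows step $r$. For
$u\ge1$, step $(r,u)$ is placed at the beginning of tick $t(r)+u+1$, or at the
end of the script if there is no such tick. With $N_{r,u}=0$ for $u\ge K$, we
have
\begin{gather*}
f_t=m-\sum_{r:\,t(r)<t}N_{r,\,t-t(r)-1},\qquad
w_t=\sum_{r:\,t(r)=t}s(S_r),\\
\ell=\max\bigl(\{t(r):|S_r|>0\}\cup\{t(r)+u+1:N_{r,u}>0\}\bigr).
\end{gather*}
Feasibility means that $\sum_r|S_r|$ is the number of jobs, and that
$\sum_{r:\,t(r)=t}N_{r,0}\le f_t$ for all $t\le T$. These formulas define
$\Phi=\Psi/D$ for every array $N$. This function is nondecreasing in the counts
and $1$-Lipschitz in the weights.

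We apply Theorem~\ref{thm:release} with $\zeta=\eps/D$. By
Theorem~\ref{thm:tick}(1), we obtain a batch policy with
$\E\Psi\le\OPT'+O(\eps)$. We run the medium jobs, and then execute the batch
policy as in Theorem~\ref{thm:tick}(2). This gives a policy $\pi$ with
$\E\min(C_\pi,D)\le\OPT'+O(\eps)$, to which we apply Lemma~\ref{lem:trunc}. The
values $R$, $K$ and $1/\zeta$ are bounded by functions of $\eps$ and $\rho$,
and so the running time is polynomial. \qed
\end{proof}

\section{Conclusion}

We have shown that the optimal expected makespan of stochastic jobs can be
approached arbitrarily well in polynomial time on any fixed number of machines,
whatever the distributions. The same holds on any number of machines for
regular instances. So in these cases the factor of list scheduling is no
barrier, although an optimal policy may use exponentially many states.

Two questions remain. The exponent of our running time is a tower of
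exponentials in $1/\eps$ and $\rho$, and it would be interesting to find an
efficient scheme. Further, we leave open the instances that are not regular for
any fixed $\rho$. There, unboundedly many jobs can reveal within a single tick
whether they are long. Theorem~\ref{thm:release} makes no assumption on the
distributions, and so the missing step is a substitute for
Theorem~\ref{thm:tick}.

\appendix
\section{Appendix}

\subsection{Missing proofs of Section~\ref{sec:prelim}: Huge durations can be
ignored}

\begin{proof}[of Lemma~\ref{lem:trunc}]
Truncation makes every duration stochastically smaller, and so $\OPT'\le2$
by~\eqref{eq:graham}. Let $\mathcal H$ be the event $M>H$. Conditioned on its
complement, the durations are those of the truncated instance. On $\mathcal H$
every makespan is at least $M$. Since $\Pr[\mathcal H]\le\eps^3/H$, we get
\begin{equation}\label{eq:lower}
\OPT\ge\OPT'+\E[M\mathbf 1_{\mathcal H}]-2\eps^3 .
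\end{equation}
The new policy follows $\pi$ until time $D$, or until some job has run longer
than it can in the truncated instance. Then it switches to list scheduling. Let
$c=\E\min(C_\pi,D)\le3$.

Condition first on the complement of $\mathcal H$. If $C_\pi\le D$, then the
makespan is $C_\pi$. Otherwise it is at most $D+H+W$ by~\eqref{eq:graham}. The
second case has probability at most $3/D$, and $\E W^2\le1+H\le2H$. By the
Cauchy--Schwarz inequality, the conditional expected makespan is at most
$c+3H/D+\sqrt{6H/D}=c+O(\eps)$.

On $\mathcal H$ we have
$\sum_jX_j-M\le\sum_jX_j\ind{X_l>H\text{ for some }l\ne j}$. By independence,
the right-hand side has expectation at most $m\Pr[\mathcal H]$. So,
by~\eqref{eq:graham}, the contribution of $\mathcal H$ to the expected makespan
is at most
$\E[M\mathbf 1_{\mathcal H}]+(D+1)\Pr[\mathcal H]
\le\E[M\mathbf 1_{\mathcal H}]+2\eps$.
Adding both contributions and using~\eqref{eq:lower} proves the lemma. \qed
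\end{proof}

\subsection{Missing proofs of Section~\ref{sec:tick}: Policies and batch
policies are equally good}

\begin{proof}[of Lemma~\ref{lem:gap}]
We have $b_{i+1}\le b_i/\rho\le b_i/2$. For every $x\ge0$,
\[
\sum\nolimits_i\min(x,b_i)\ind{x>b_{i+1}}\le3x,
\]
because the terms with $b_i<x$ sum to at most $2x$, and at most one other term
is nonzero. So the values of $\sum_{j\text{ wild}}\E Z_j$, summed over all $i$,
give at most $3\rho$.

A job that is medium for $b_i$ has
$\min(\max X_j,1)\le\rho\min X_j\le\rho b_i\le\eps$, and hence
$\max X_j\le\rho\min X_j\le\eps$. It is not medium for any $i'\ge i+2$, since
this would give $\rho\min X_j\le\rho b_{i+2}\le b_{i+1}<\max X_j$. So the
values of $\frac1m\sum_{j\text{ medium}}\E X_j$, summed over all $i$, give at
most $2$. Among the first $(3\rho+2)/\eps$ indices there is therefore one for
which the two values together are at most $\eps$. \qed
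\end{proof}

\subsubsection{Weights and actual durations.}
Let $A_t=\sum_{j:\,t_j=t}Y_j$. The next lemma compares $A_t$ with $w_t$. Its
error does not depend on the size of $w_t$.

\begin{lemma}\label{lem:sand}
Suppose that the jobs are selected one at a time, and that the next job and its
tick depend only on coin flips and on the durations of the jobs selected
before. Then
\[
\E\sum_{t\le T}\bigl(w_t-(1+\eps)A_t\bigr)^+\le2\eps
\qquad\text{and}\qquad
\E\sum_{t\le T}\bigl(A_t-(1+\eps)w_t\bigr)^+\le\eps .
\]
\end{lemma}
\begin{proof}
Let $\theta=\eps/a$, so that $0\le\theta Y_j\le\eps$. For $0\le x\le1$ we have
$e^{x}\le1+x+x^2$ and $e^{-x}\le1-x+x^2/2$. Hence
\[
\E e^{\theta Y_j}\le e^{\theta(1+\eps)s_j},\qquad
\E e^{-\theta Y_j}\le e^{-\theta(1-\eps/2)s_j}\le e^{-\theta s_j/(1+\eps)} .
\]
Multiplying these bounds along the selection gives
$\E e^{\theta(A_t-(1+\eps)w_t)}\le1$ and
$\E e^{\theta(w_t/(1+\eps)-A_t)}\le1$. Now use $x^+\le e^{\theta x}/\theta$ and
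$T/\theta\le\eps$. \qed
\end{proof}

\subsubsection{The earliest-first replay.}
A \emph{sequential policy} is defined like a batch policy, except that it
releases one job per round and may use any number of rounds per tick.

\begin{lemma}\label{lem:seq}
For every policy $\pi$ there is a sequential policy with
$\E\Psi\le(1+3\eps)\E C_\pi+O(\eps)$.
\end{lemma}
\begin{proof}
Let $\alpha=1+3\eps$ and $\mathit{tick}(\tau)=\lfloor\alpha\tau/\delta\rfloor+1$.
The sequential policy simulates $\pi$ and releases the jobs in the order in
which $\pi$ starts them. A job started at time $\tau$ is released in tick
$\mathit{tick}(\tau)$. As soon as $L_j$ is known, the simulation draws $X_j$
from its distribution conditioned on $L_j$. Since $3\eps b/\delta=3$, we have
\begin{equation}\label{eq:stretch}
\mathit{tick}(\tau')-\mathit{tick}(\tau)>(\tau'-\tau)/\delta+2
\qquad\text{whenever }\tau'-\tau\ge b .
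\end{equation}

We first check that the simulation has the information it needs. At simulated
time $\tau'$ it must know whether a job $j$ started at $\tau\le\tau'$ has
completed, and if so, when. If $L_j=0$, this is known. If $j$ is long and
$\tau'-\tau\le b$, it has not completed. Otherwise let
$u=\mathit{tick}(\tau')-t_j-1$. The sequential policy either knows $L_j$, or
knows that $L_j>u$. In the second case $X_j>u\delta>\tau'-\tau$
by~\eqref{eq:stretch}, and so $j$ has not completed.

If a job would be released after tick $T$, then $\Psi=D\le\alpha C_\pi$. Assume
that this does not happen. By~\eqref{eq:stretch}, the job that follows a long
job $j$ on its machine is released after tick $t_j+L_j$. So the jobs of tick
$t$ use at most $f_t$ machines, and the long ones use distinct machines. Hence
the schedule is feasible. The jobs of tick $t$ start within an interval of
length $\delta/\alpha$, and therefore
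\[
(1+\eps)A_t\le(1+\eps)(\delta/\alpha+a)f_t\le\delta f_t .
\]
Further, $\delta\ell\le\alpha C_\pi+2\delta$. So in all cases
$\Psi\le\alpha C_\pi+2\delta+\sum_{t\le T}(w_t-(1+\eps)A_t)^+$, and the first
bound of Lemma~\ref{lem:sand} finishes the proof. \qed
\end{proof}

\subsubsection{From sequential policies to batch policies.}
The \emph{mass} of a wild job is $\Pr[X_j>b]+s_j$. It is at most $\E X_j/b$,
and so the total mass is at most $\Lambda$. Let $G$ be the number of wild jobs
that are long. We have $\E G\le\Lambda$.

\begin{proof}[of Theorem~\ref{thm:tick}(1)]
By Lemma~\ref{lem:seq}, some sequential policy $\pi$ has
$\E\Psi\le\OPT'+O(\eps)$. We fix its coin flips in the best way, and define it
arbitrarily on impossible histories. The batch policy simulates $\pi$, and
treats its requests as follows.
\begin{itemize}
\item A tame job is noted, and is released in the last round of the current
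tick. Whether it is long is known in advance.
\item For a wild job that has already been released, the known answer is given.
\item For a fresh wild job $j_1$, we continue $\pi$ hypothetically to the end of
the tick, assuming that no further wild job is long. Let $j_1,j_2,\dots$ be the
fresh wild jobs that it requests. The next \emph{block} is the longest prefix
of this list with mass at most $\gamma$, or $\{j_1\}$ if that prefix is empty.
We release the block in one round, and resume $\pi$ with the true answers.
\end{itemize}
The batch policy gives up if a block contains two long jobs, or if a tick needs
more than $B$ rounds.

Given the past, a block of mass $x\le\gamma$ contains two long jobs with
probability at most $x^2\le\gamma x$, and the other blocks are singletons. The
blocks are disjoint. So the first failure has probability at most
$\gamma\Lambda$.

Consider a block that has no long job and is not the last block of its tick.
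Then $\pi$ follows the hypothetical run through it, and the next block begins
with the next job of the same list. So the two blocks together have mass
greater than $\gamma$. There are at most $2\Lambda/\gamma$ such blocks. Hence a
tick needs at most $2\Lambda/\gamma+G+2$ rounds. By Markov's inequality, the
second failure has probability at most $\Pr[G>\Lambda/\gamma]\le\gamma$.

Suppose that there is no failure, and that $\pi$ produces a feasible schedule.
Every job is released in the same tick as under $\pi$, with one possible
exception: a job that follows the long job of its block may be released
earlier. Such jobs have length $0$, and their total weight is at most
$\gamma G$. So the new schedule is feasible, has the same $f_t$ and no larger
$\ell$, and its overtime is larger by at most $\gamma G$. Since costs are at
most $D$, the expected cost grows by at most
$D(\gamma\Lambda+\gamma)+\gamma\Lambda\le3\eps$. \qed
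\end{proof}

\subsubsection{Executing a batch policy.}

\begin{proof}[of Theorem~\ref{thm:tick}(2)]
Call a running job \emph{recognized} if it is tame and long, or if it has run
for time $b$ without completing. Recognized jobs are long. The policy $\pi$
executes each tick as follows.
\begin{itemize}
\item In each round it puts the tame long jobs of the released set aside, and
runs the others by list scheduling. The round ends when all of these have
completed or are recognized.
\item If all $m$ machines run recognized jobs while some of these jobs are
unstarted, then the round ends as well. The unstarted jobs are \emph{postponed},
and the batch policy is told that their length is $0$.
\item After the last round, $\pi$ starts the jobs that it has put aside. Then
it waits, if necessary, until the tick has lasted for time $\delta$.
\end{itemize}
Once all jobs are released and all started jobs have completed, $\pi$ runs the
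postponed jobs one after another. If the jobs put aside do not fit, or if some
jobs are unreleased after tick $T$, it switches to list scheduling.

A long job $j$ that is not postponed starts by the end of tick $t_j$, and every
tick lasts at least $\delta$. So $\pi$ knows whether $L_j>u$ at the beginning
of tick $t_j+u+1$, and $j$ completes by the end of tick $t_j+L_j$. In
particular, at least $f_t$ machines are free when tick $t$ begins.

We compare $\pi$ with the run of the batch policy on the true lengths, using
the same coin flips. The two agree until a long job is postponed. If this first
happens in tick $t$, then at least $f_t$ of the $m$ recognized jobs were
released in tick $t$, and so the tick schedule is infeasible. If $\Psi=D$,
then trivially $\min(C_\pi,D)\le\Psi$. So assume that $\Psi<D$. Then the runs
agree throughout, the jobs put aside always fit, and $\ell\le T$.

Fix a tick $t\le\ell$. Let $e_t$ be the number of wild long jobs released in
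it, let $Z(t)$ be the sum of $Z_j$ over its wild jobs, and let
$x_t=(A_t-(1+\eps)\delta f_t)^+$.

\emph{Claim.} The duration of tick $t$, plus the durations of the jobs
postponed in it, is at most $(1+\eps)\delta(1+e_t)+x_t+Ba+2Z(t)$.

\begin{itemize}
\item Case 1: $f_t>e_t$. At least $f_t-e_t$ machines run no long job during the
rounds, and so no job is postponed. Consider a round, and let $A'$ and $Z'$ be
its shares of $A_t$ and $Z(t)$. Until the last start of the round, these
machines are busy with jobs of the round that are not long. This takes time at
most $(A'+Z')/(f_t-e_t)$. Afterwards every job $j$ of the round completes or is
recognized within time $\min(X_j,b)\le a+Z'$. So the rounds take time at most
$A_t/(f_t-e_t)+Ba+2Z(t)$. The claim follows from
$A_t\le(1+\eps)\delta f_t+x_t$ and $f_t/(f_t-e_t)\le1+e_t$.
\item Case 2: $f_t\le e_t$. At every moment of a round some unrecognized job is
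running, and no postponed job is long. So the rounds and the postponed jobs
together take at most the sum of $\min(X_j,b)$ over the jobs of the tick that
are not put aside. This sum is $A_t+Z(t)\le(1+\eps)\delta e_t+x_t+Z(t)$. The
final waiting adds at most $\delta$.
\end{itemize}

All jobs that are not postponed complete by the end of tick $\ell$. We sum the
claim over $t\le\ell$, and use
$x_t\le(A_t-(1+\eps)w_t)^++(1+\eps)(w_t-\delta f_t)^+$. This gives
\[
\min(C_\pi,D)\le(1+\eps)\Psi+2\delta G+TBa+2\sum_{j\text{ wild}}Z_j
+\sum_{t\le T}\bigl(A_t-(1+\eps)w_t\bigr)^+ ,
\]
and the inequality also holds if $\Psi=D$. We have $TBa\le\eps$. Since $Z_j=b$
for every wild long job, $\delta G\le\sum_jZ_j$. Lemma~\ref{lem:gap} and the
second bound of Lemma~\ref{lem:sand} now bound the expectation of the
right-hand side by $(1+\eps)\E\Psi+O(\eps)$. \qed
\end{proof}

\subsection{Missing proofs of Section~\ref{sec:comp}: The abstraction is
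accurate and can be searched}

\subsubsection{Rounding the counts.}

\begin{proof}[of Lemma~\ref{lem:slack}]
Let $\pi$ be an optimal policy for the release problem. We run $\pi$ on fake
lengths $L_j'\ge L_j$, so that the fake counts exceed the decoded true counts.

Suppose that $\pi$ releases $S$. Let $p_{j,u}=\Pr[L_j>u]$, so that
$\sigma_u^2=\sum_{j\in S}p_{j,u}(1-p_{j,u})$. Put $\theta_u=\eta/\sigma_u$ if
$\sigma_u\ge\eta^{-3}$, and $\theta_u=0$ otherwise. For $j\in S$ define
\[
h_j(k)=\sum_{u<K}\theta_u\bigl(\ind{k>u}-p_{j,u}\bigr),\qquad
\Pr[L_j'=k]=\bigl(1+h_j(k)\bigr)\Pr[L_j=k].
\]
This is a distribution, because $|h_j|\le K\eta^4\le1$ and $\E h_j(L_j)=0$. The
indicators $\ind{L_j>u}$ are nested, and so their covariances are nonnegative.
Hence, for every level $u$,
\begin{equation}\label{eq:tilt}
\begin{aligned}
\Pr[L_j'>u]-p_{j,u}
&=\sum_{u'}\theta_{u'}\mathrm{Cov}\bigl(\ind{L_j>u'},\ind{L_j>u}\bigr)\\
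&\ge\theta_u\,p_{j,u}(1-p_{j,u})\;\ge\;0 .
\end{aligned}
\end{equation}
So we can couple $L_j'\ge L_j$, independently for different jobs. The new
policy draws $L_j'$ from this coupling when it learns $L_j$. This is early
enough: as long as $L_j>u$, it can report that $L_j'>u$. It shows only the fake
lengths to $\pi$, and releases the sets that $\pi$ chooses.

We first show that $\pi$ hardly notices the change. By the Cauchy--Schwarz
inequality,
\[
\sum_{j\in S}\E h_j(L_j)^2\le K\sum_u\theta_u^2\sigma_u^2\le K^2\eta^2 .
\]
So the $\chi^2$-divergence of $(L_j')_{j\in S}$ from $(L_j)_{j\in S}$ is
$\prod_j(1+\E h_j(L_j)^2)-1\le e^{K^2\eta^2}-1\le2K^2\eta^2$. Their total
variation distance is at most half the square root of this, and so at most
$K\eta$. Summing over the release steps, the expected value of $\Phi$ at the
fake counts exceeds the optimum by at most $RK\eta$.

Now let $N$ and $N'$ be the true and the fake count of $S$ at level $u$. If
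$\theta_u=0$, then $g_u=1$, and a finite symbol is decoded as
$\hat N=N\le N'$. Otherwise $N'-N$ is a sum of independent indicators. Its mean
is at least $\eta\sigma_u\ge\eta^{-2}$ by~\eqref{eq:tilt}, and its variance is
at most its mean. By Chebyshev's inequality, $N'-N\ge\eta\sigma_u/2$ except with
probability $4\eta^2$. Since $2(g_u-1)\le\eta\sigma_u/2$,
inequality~\eqref{eq:decode} then gives $\hat N\le N'$.

Finally, $y=(N-c_u)/g_u$ satisfies $\E y^2\le\eta^{-6}+1\le2\eta^{-6}$, and the
symbol $\infty$ requires $|y|>\Gamma$. So this symbol has probability at most
$2\eta^2$. Altogether, except with probability $6RK\eta^2\le RK\eta$, the
abstract cost is at most the value of $\Phi$ at the fake counts. \qed
\end{proof}

\subsubsection{Forecasts suffice.}
We describe the future of a released set by a nested distribution. Let
$\mathcal P_K$ be a single point. For $u<K$, let $\mathcal P_u$ be the set of
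finitely supported distributions on $\Sigma\times\mathcal P_{u+1}$. The
distance between $(z,x)$ and $(z',x')$ is $1$ if $z\ne z'$, and $d(x,x')$
otherwise. The distance $d$ between two elements of $\mathcal P_u$ is the least
expected distance under a coupling. These are metrics, bounded by $1$.

Fix a released set with its canonical frame, and let $I$ contain its jobs with
$L_j\ge u$. The reveal step at level $u$ produces a random subset
$I'\subseteq I$ and a symbol $z$. Let $\nu_K(I)$ be the point of
$\mathcal P_K$, and let $\nu_u(I)\in\mathcal P_u$ be the distribution of
$(z,\nu_{u+1}(I'))$. A forecast also defines an element
$\hat\nu\in\mathcal P_u$. It is the uniform distribution on the $\beta$ pairs
formed by the label of an edge leaving the root and the element of
$\mathcal P_{u+1}$ defined by the subtree below that edge.

\begin{lemma}\label{lem:sample}
There is a constant $\beta$ such that
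$\E\,d(\hat\nu,\nu_u(I))\le(K-u)\eta$ for every set, frame, $u$ and $I$.
\end{lemma}
\begin{proof}
We first show that, for every $\theta>0$, each $\mathcal P_u$ can be
partitioned into finitely many classes of diameter at most $\theta$. This is
clear for $u=K$. Suppose that $\Sigma\times\mathcal P_{u+1}$ is partitioned
into $k$ classes of diameter at most $\theta/2$. Classify the elements of
$\mathcal P_u$ by the probabilities of these classes, rounded down to multiples
of $\theta/k$. Two elements with the same rounded probabilities can be coupled
to fall into the same class except with probability $\theta/2$. So their
distance is at most $\theta$.

Now choose $k$ such that every $\Sigma\times\mathcal P_{u+1}$ has a partition
into $k$ classes of diameter at most $\eta/2$, and let $\beta=k/\eta^2$. Draw
$\beta$ independent samples from an element of $\mathcal P_u$. The expected
total variation distance between the frequencies of the classes and their
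probabilities is at most $\frac12\sqrt{k/\beta}=\eta/2$. So the empirical
distribution is at expected distance at most $\eta$ from the sampled one.

The lemma follows by downward induction on $u$. Replace the subtree below each
child of the root by $\nu_{u+1}(I')$, where $I'$ is the set that the child
carries. This moves $\hat\nu$ by an expected distance of at most $(K-u-1)\eta$,
and the result is an empirical distribution of $\nu_u(I)$. \qed
\end{proof}

\begin{proof}[of Lemma~\ref{lem:plan}]
Consider the $i$-th step of the script. Let $h$ list the sets released and the
symbols of the counts revealed before it. Let $\vec x$ contain, for every
released set $S_r$, an arbitrary element $x_r$ of the space $\mathcal P_u$ of
its next level. We define $V_i(h,\vec x)$ by backward induction.
\begin{itemize}
\item After the last step, it is the abstract cost determined by $h$.
\item At a reveal step of $S_r$, it is the expectation of $V_{i+1}$ when
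$(z,x')$ is drawn from $x_r$, the symbol $z$ is appended to $h$, and $x_r$ is
replaced by $x'$.
\item At a release step, it is the minimum of $V_{i+1}$ over all sets $S$ of
unreleased jobs, where $S$ is appended to $h$ and $\nu_0(S)$ to $\vec x$.
\end{itemize}
These are the Bellman equations of the abstract problem. So, if $\vec x$
consists of the true elements $\nu_u(I)$, then $V_i(h,\vec x)$ is the optimal
expected abstract cost from the current state. Moreover,
\begin{equation}\label{eq:lip}
|V_i(h,\vec x)-V_i(h,\vec x')|\le\sum\nolimits_rd(x_r,x_r') .
\end{equation}
This follows by backward induction. A minimum preserves the bound. At a reveal
step we use an optimal coupling of $x_r$ and $x_r'$. If the symbols agree we
apply the induction hypothesis, and if they differ we use that all values lie
in $[0,1]$.

Consider the policy that, at every release step, chooses a set attaining the
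minimum above when $\vec x$ is replaced by the elements defined by the fresh
forecasts. Ties are broken in a fixed way. By induction on the release steps,
its choice is a function of the history. So this policy is a plan with
canonical frames.

Follow the true value $V_i$ along a run of the plan. A reveal step does not
change its expectation. By~\eqref{eq:lip}, a release step increases it by at
most $2\sum_rd(\hat\nu_r,x_r)$, where $\hat\nu_r$ is the forecast for $S_r$. By
Lemma~\ref{lem:sample}, this has expectation at most $2RK\eta$. There are $R$
release steps, the first value is the optimum of the abstract problem, and the
last value is the abstract cost of the run. \qed
\end{proof}

\subsubsection{Signatures determine records.}

\begin{proof}[of Lemma~\ref{lem:sig}]
Let $y\in\mathbb R^Q$ be given by $y_k=(N^{(k)}-c_{u_k})/g_{u_k}$, and define
$y'$ in the same way for $S'$. The means of the counts of both sets are within
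$2$ of the centres, and their variances are at most $\sigma_u^2+1$. So $y_k$
and $y_k'$ have second moments at most $\eta^{-6}+5\le2\eta^{-6}$.

Given $y_k$, entry $k$ of the record is $z\in\{-\Gamma,\dots,\Gamma\}$ with
probability $\varphi_z(y_k)=(1-|y_k-z|)^+$, and it is $\infty$ with the
remaining probability $\varphi_\infty(y_k)$. The offsets $U$ are independent.
So a record $\vec z\in\Sigma^Q$ has probability $\E F_{\vec z}(y)$, where
$F_{\vec z}(y)=\prod_k\varphi_{z_k}(y_k)$. Each function $\varphi_z$ takes
values in $[0,1]$, is $1$-Lipschitz, and has one constant value on
$|y_k|\ge\Gamma+1$.

Let $\eta'=\eta/|\Sigma|^Q$. Choose a constant $P\ge\Gamma+1$ with
$2Q\eta^{-6}/P^2\le\eta'$. By Chebyshev's inequality, each of $y$ and $y'$
leaves the box $[-P,P]^Q$ with probability at most $\eta'$. The restriction of
$F_{\vec z}$ to this box extends to a Lipschitz function with period $2P$ in
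every coordinate. By Fej\'er's theorem, some Fej\'er mean $F_{\vec z}^*$ of the
extension approximates it uniformly within $\eta'$. The degree required depends
only on $P$, $Q$ and $\eta'$. So $F_{\vec z}^*$ is a trigonometric polynomial
with frequencies in a fixed finite set $\Omega$, and its coefficients have
modulus at most $1$. We obtain
\[
|\E F_{\vec z}(y)-\E F^*_{\vec z}(y)|\le2\eta',
\]
and the same bound for $y'$.

By the independence of the vectors $J_j$, the value
$\E e^{\mathrm i\,\omega\cdot y}$ is $\chi_\omega(S)$ times a number of modulus
$1$ that depends only on $\omega$ and the frame. With $\lambda=\eta'/|\Omega|$
we therefore get $|\E F^*_{\vec z}(y)-\E F^*_{\vec z}(y')|\le\eta'$. So the
probabilities of $\vec z$ under $S$ and under $S'$ differ by at most $5\eta'$.
Summing over $\vec z$, the total variation distance is at most
$5\eta/2\le3\eta$. \qed
\end{proof}

\end{document}
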